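\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newenvironment{proof}{\par\noindent Proof:\ }{\hfill$\Box$\medskip}

\newcommand{\CC}{{\bf C}}
\newcommand{\ZZ}{{\bf Z}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\loc}{{\rm loc}}

\title{On the strong monodromy conjecture for Schubert divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

{\bf Abstract.-} We prove the strong monodromy conjecture, with
multiplicities, for the highest weight matrix coefficient of every
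irreducible representation of a split semisimple group. These functions
define all the effective combinations of Schubert divisors in all flag
varieties $G/P$. The result holds over every $p$-adic field, and also in
several variables.

{\bf Math. Classification:} 11S40, 14F10, 14M15, 17B10, 22E50.

\section{Introduction}

Let $G$ be a split, simply connected, semisimple group, with a maximal
torus and a Borel subgroup fixed. Let $\mu\neq0$ be a dominant weight. We
denote by $f^\mu$ the regular function $g\mapsto\pr{v^*}{gv}$, where $v$ is
a highest weight vector of the irreducible representation of highest weight
$\mu$ and $v^*$ is the dual weight vector. If $\mu=\sum\mu_i\varpi_i$, then
$f^\mu=\prod f_i^{\mu_i}$, where the $f_i=f^{\varpi_i}$ are the generalized
principal minors. The equations $f_i=0$ define the Schubert divisors.

The Bernstein--Sato polynomial $b_\mu(s)$ is the monic generator of the
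ideal of the $b(s)$ such that
$b(s)f^{s\mu}\in\DD[s]f^{(s+1)\mu}$, where $\DD$ is the ring of
differential operators on $G_\CC$. For a $p$-adic field $F$ and a locally
constant, compactly supported function $\varphi$ on $G(F)$, Igusa's zeta
function is
$$Z_\mu(s,\varphi)=\int_{G(F)}|f^\mu(g)|^s\varphi(g)\,dg .$$
The {\em strong monodromy conjecture} (see \cite{De}) predicts, for an
arbitrary polynomial and almost all $p$, that the real part of each pole of
the zeta function is a root of the Bernstein--Sato polynomial. It is known,
for example, for plane curves \cite{Lo}, for reduced irreducible regular
prehomogeneous spaces \cite{KSZ} and for a class of homogeneous polynomials
in three variables \cite{BV}. There is a version for several functions
\cite{Bu}.

We first bound the denominator of the zeta function by a product attached to
a principal $sl_2$ in the dual Levi subgroup (proposition \ref{poles}). Then
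we show that the corresponding product of linear forms divides $b_\mu$
(proposition \ref{roots}). Together they give the conjecture for every
$f^\mu$, and they bound the order of each pole by the multiplicity of the
root (theorem \ref{main}).

For regular $\mu$ the two sides are classical: they are described by
\cite{Ca} and by Kashiwara's $b$-function \cite{Ka}. For singular $\mu$ most
of the candidate poles have to cancel. To our knowledge the conjecture was
then known only in special cases, such as those in which $f^\mu$ reduces to
a determinant, a Pfaffian or a quadric. The polynomials $b_\mu$ were studied
by Gyoja \cite{Gy}, who related them, in part conjecturally, to generalized
Verma modules. The principal $sl_2$ comes from \cite{BK}. The poles of the
corresponding intertwining operators were determined for Siegel parabolic
subgroups in \cite{PSR}, and for the maximal parabolic subgroups of
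classical groups and of $G_2$ in \cite{Hs}. Our proofs use no
classification. The first one adapts the geometry behind the induction
theorem of \cite{KL}. The second one measures the depth of Jantzen's
filtration \cite{Ja}.

The conjecture for arbitrary polynomials remains open. We do not treat zeta
functions twisted by a ramified character, and $b_\mu$ is always the global
polynomial. The last section contains two explicit examples.

\section{Poles and roots in the general case.}

Let $P=LU$ be the standard parabolic subgroup whose character group is
$\Lambda=\bigoplus_{\mu_i>0}\ZZ\varpi_i$, and let $P^-=LU^-$ be the opposite
one. Put $\fa^*=\Lambda\otimes\CC$. For
$\lambda=\sum\lambda_i\varpi_i\in\fa^*$ we write
$f^\lambda=\prod f_i^{\lambda_i}$. On the big cell $\Omega=U^-P$ we have
$f^\lambda(u^-p)=\lambda(p)$ for $\lambda\in\Lambda$. We write the half sum
of the positive roots as $\rho=\rho_L+\rho_P$, with $\rho_P\in\fa^*$. The
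Weyl groups of $G$ and $L$ are $W$ and $W_L$, and $w_0$ is the longest
element of $W$.

Let $\check G$ be the complex dual group, $\check T\subset\check L$ the dual
torus and Levi subgroup, and $\check\fu^\pm$ the two nilradicals. The roots
of $\check\fu^+$ are the coroots $\alpha^\vee$, for $\alpha$ a root of $U$.
Let $e$ be the sum of simple root vectors of $\check L$. We decompose
$\check\fu^+$ into irreducible modules under the centre of $\check L$ and
the principal $sl_2$ of $\check L$ through $e$, and we call the summands
{\em strings}. The coroots of a string have a common restriction $\beta$ to
$\fa^*$. Their heights $\pr{\rho}{\alpha^\vee}$ are consecutive integers
$a,a+1,\dots,a'$, and
\begin{equation}\label{centre}
a+a'=2\pr{\rho_P}{\beta},\qquad \pr{\mu}{\beta}\in\ZZ_{>0}.
\end{equation}
If $q$ is the order of the residue field of $F$, we define
$$\Delta(\lambda)=\prod_{\rm strings}(\pr\lambda\beta+a),\qquad
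\Delta_q(\lambda)=\prod_{\rm strings}\bigl(1-q^{-\pr\lambda\beta-a}\bigr),$$
$$\Delta'_q(\lambda)=\prod_{\rm strings}
\bigl(1-q^{-\pr\lambda\beta-a'-1}\bigr).$$
The last two products belong to $R=\CC[q^{\pm\lambda_i}]$. They are coprime.
Indeed, by (\ref{centre}) the real part of $\pr{\lambda+\rho_P}{\beta}$ is
$\geq0$ on the zeros of a factor of $\Delta_q$ and $<0$ on those of a factor
of $\Delta'_q$, and two proportional forms $\beta$ have a positive ratio.

\subsection*{The poles.}

Put $Z(\lambda,\varphi)=\int\prod|f_i|^{\lambda_i}\varphi\,dg$, and let $K$
be the group of integral points of $G$. Let $I$ be the representation of
$G(F)$, by left translations, on the locally constant $R$-valued functions
such that $\psi(gp)=|(\lambda+2\rho_P)(p)|^{-1}\psi(g)$. Let $I'$ be the
representation induced from $P^-$ with the same normalized parameter. The
standard intertwining operator
$$({\bf M}\psi)(g)=\int_{U^-(F)}\psi(gu)\,du$$
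maps $I$ to $I'\otimes{\rm Frac}(R)$. If $d_rp$ is a right Haar measure on
$P(F)$, then $\varphi^\flat(g)=\int\varphi(gp)|\lambda(p)|\,d_rp$ belongs to
$I$, and integration over the big cell gives
\begin{equation}\label{ZM}
Z(\lambda,\varphi)=({\bf M}\varphi^\flat)(1).
\end{equation}

Let $\HH$ be the Iwahori--Hecke algebra over $R$. It has the Bernstein
generators $T_\sigma$, for $\sigma$ a simple reflection, and $\theta_x$, for
$x$ a character of $\check T$. We will use the following known results.
\begin{itemize}
\item (Gindikin--Karpelevich formula, \cite[Th. 3.1]{Ca}.) With suitable
measures, $\int_K{\bf M}\psi={\bf c}(\lambda)\int_K\psi$, where
$${\bf c}(\lambda)=\prod_{\alpha\ {\rm root\ of}\ U}
\frac{1-q^{-1-\pr{\lambda+\rho}{\alpha^\vee}}}
{1-q^{-\pr{\lambda+\rho}{\alpha^\vee}}}
=\frac{\Delta'_q(\lambda)}{\Delta_q(\lambda)} .$$
The second equality holds because the product telescopes along each string.

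\item (\cite{Bo}, \cite{Ca}.) The representation $I$ lies in the Iwahori
block, so it is generated by its Iwahori-fixed vectors.

\item (See \cite[\S1]{HKP}.) The $\HH$-module $J$ of these vectors is free of
rank $|W/W_L|$ over $R$. It is induced from the character
$$T_\sigma\mapsto q\quad(\sigma\in W_L),\qquad
\theta_x\mapsto x(q^{\rho_L}z)$$
of the parabolic subalgebra of type $L$. Here $z=q^{\pm(\lambda+\rho_P)}$ is
a point of the centre of $\check L$; the sign depends on conventions and will
play no role. The generator is the function supported on the Iwahori orbit
of the base point of $G/P$. It is the image of the generator of the principal
series under averaging over $K\cap L(F)$. Since $P^-$ is conjugate to the
standard parabolic subgroup with Levi factor $L'=w_0Lw_0^{-1}$, the module
$J'$ attached to $I'$ has the same description, with $L'$ and $w_0z$.

\item (\cite{Lu}; see also \cite[Ch. 7]{CG}.) Let $\BB$ be the variety of
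Borel subalgebras for $\check G$. Let $\pi_\sigma$ be its
${\bf P}^1$-fibration of type $\sigma$ and $\omega_\sigma$ the relative
cotangent bundle. Put $A=\check T\times\CC^*$ and let $c$ be the identity
character of $\CC^*$. On the equivariant Grothendieck group $K^A(\BB)$ the
operators
$$C_\sigma=(1-c[\omega_\sigma])\,\pi_\sigma^*\pi_{\sigma*},\qquad
T_\sigma=C_\sigma-1,$$
and the tensor products $\theta_x$ with line bundles satisfy the relations
of the affine Hecke algebra with parameter $c$. The bundle defining
$\theta_x$ has weight $x$ at the standard Borel subalgebra. Up to
normalization, these are the adjoints of the Demazure--Lusztig operators.
\end{itemize}

Let $\fb^\pm\in\BB$ be the sum of $\check\fu^\pm$ and of the standard Borel
subalgebra of $\check L$. Both contain $e$. Let $S\subset A$ be the group of
the pairs $(g,c)$ such that ${\rm Ad}(g)e=ce$. The point $(q^{\rho_L}z,q)$
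of $S$ gives a map from the representation ring of $S$ to $R$. Extending
scalars in $K^S(\BB)$ we obtain an $\HH$-module ${\mathcal K}$. It contains
the classes $[\fb^\pm]$ of the two points.

\begin{proposition}\label{K}
There are isomorphisms $J\simeq\HH[\fb^+]$ and $J'\simeq\HH[\fb^-]$ which
send the generators to $[\fb^+]$ and $[\fb^-]$. Moreover
$$\varepsilon^\pm\,[\fb^\mp]\in\HH[\fb^\pm],$$
where $\varepsilon^\pm$ is a product, over the strings, of binomials
$1-\gamma\,\beta(z)^{\mp1}$ with constants $\gamma\in\CC^*$.
\end{proposition}

\begin{proof}
The vector $[\fb^+]$ has weight $q^{\rho_L}z$ for the $\theta_x$, and
$[\fb^-]$ has weight $q^{\rho_{L'}}w_0z$. Consider a fibre of some
$\pi_\sigma$ which passes through $\fb^\pm$ and lies in its
$\check L$-orbit. The vector field defined by $e$ on this line has a double
zero at $\fb^\pm$, where the cotangent weight is $q$. Therefore
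$C_\sigma[\fb^\pm]=(1+q)[\fb^\pm]$. This gives surjections
$J\to\HH[\fb^+]$ and $J'\to\HH[\fb^-]$. From now on the two signs are
symmetric, and we treat the upper one.

Let $\check B$ be the Borel subgroup with Lie algebra $\fb^+$, and let $\fn$
be the nilradical of $\fb^+$. The group $\Gamma=\check B\times\CC^*$ acts on
$\fn$ by $(g,c)x=c^{-1}{\rm Ad}(g)x$, and it acts on
$$Y=\{(x,\fb)\in\fn\times\BB\ :\ x\in\fb\}.$$
Let $r:K^A(Y)\to K^A(\fn\times\BB)\simeq K^A(\BB)$ be the direct image
followed by the Thom isomorphism.

We first compute the image of $r$. Let $\fp_\sigma(\fb)$ be the minimal
parabolic subalgebra of type $\sigma$ containing $\fb$. The scheme
$Y_\sigma=\{(x,\fb):x\in\fp_\sigma(\fb)\}$ is a ${\bf P}^1$-bundle through
$\pi_\sigma$. Inside it, $Y$ is the zero scheme of the invariant section
``$x$ modulo $\fb$'' of the line bundle $c^{-1}\omega_\sigma^{-1}$. Apply
$\pi_\sigma^*\pi_{\sigma*}$ on $Y_\sigma$ and then tensor with the Koszul
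complex of this section. This defines an operator on $K^A(Y)$ which lifts
$C_\sigma$.

Over the Schubert cell of $\fb_w=w\fb^+$, the variety $Y$ is a vector bundle
$Y_w$ with fibre $\fn\cap\fb_w$. Apply the lifted operators to the class of
$\fn\times\{\fb^+\}$, following a reduced word for $w$. The resulting class
$y_w$ is supported over the closure of that cell, and it restricts to the
structure sheaf of $Y_w$. This follows by induction: if $w\sigma>w$, the
section above is a nonzero linear form on each fibre over the new cell, and
its kernel is the fibre of $Y_{w\sigma}$. By the localization sequence the
$y_w$ generate $K^A(Y)$. Since $r(y_1)=[\fb^+]$, the image of $r$ in
${\mathcal K}$ is contained in $\HH[\fb^+]$.

On the cell of $\fb_w$ the class $r(y_w)$ is the Euler class of
$\fn/(\fn\cap\fb_w)$. If $w$ is minimal in $W_Lw$, all the roots in this
quotient belong to $\check\fu^+$, so the Euler class is nonzero in $R$. The
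same is true of the conormal Euler class of the cell, because
$q^{\rho_L}z$ is regular. By triangularity $\HH[\fb^+]$ has rank at least
$|W/W_L|$. Hence $J\to\HH[\fb^+]$ is injective.

Finally, let $O$ be the $\Gamma$-orbit of $e$ and $\BB_e$ the fibre of $Y$
over $e$. The stabilizer $\Gamma_e$ is the semidirect product of $S$ and a
unipotent group, as one sees in $\fn/[\fn,\fn]$. Thus (\cite[\S5.2]{CG})
$$K^\Gamma(Y|_O)\simeq K^{\Gamma_e}(\BB_e)\simeq K^S(\BB_e).$$
Take the class which corresponds to $[\fb^-]\in K^S(\BB_e)$, and extend it
to a class $y$ on $Y$ supported over the closure of $O$. As $S$ fixes $e$,
the image of $r(y)$ in $K^S(\BB)$ is the derived restriction of $y$ to
$\{e\}\times\BB$. Near $e$ the orbit $O$ is closed and smooth, and
equivariant sheaves on $O\times\BB$ are flat over $O$. So this restriction
is $\varepsilon^+[\fb^-]$, where $\varepsilon^+$ is the alternating sum of
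the exterior powers of the conormal space of $O$ at $e$. Since $e$ is
principal in $\check L$, the normal space is
$$\fn/[\fb^+,e]=\check\fu^+/[\check\fu^+,e].$$
It has one weight vector for each string, on which $z$ acts by $\beta(z)$.
This is the required form of $\varepsilon^+$.
\end{proof}

\begin{proposition}\label{poles}
For every $\varphi$ we have $\Delta_q(\lambda)Z(\lambda,\varphi)\in R$.
\end{proposition}

\begin{proof}
By proposition \ref{K}, multiplication by $\varepsilon=\varepsilon^-$ in
${\mathcal K}$ defines an $\HH$-linear map $\Phi:J\to J'$. Over
${\rm Frac}(R)$ the weights of the $\theta_x$ on $J'$ are distinct, and $J$
is generated by a weight vector. Hence $\Phi=u{\bf M}$ for some
$u\in{\rm Frac}(R)$. Since $J$ generates $I$, we get
$u{\bf M}(I)\subset I'$. By (\ref{ZM}), $uZ(\lambda,\varphi)\in R$ for all
$\varphi$. Let $\varphi$ be the characteristic function of a small compact
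open neighbourhood of $1$. Then $Z(\lambda,\varphi)$ is a nonzero constant,
and so $u\in R$.

To find $u$ we use the Euler characteristic $\chi:{\mathcal K}\to R$. Since
$\pi_{\sigma*}[\omega_\sigma]=-1$, the projection formula gives
$\chi\circ C_\sigma=(1+q)\chi$, that is, $\chi\circ T_\sigma=q\chi$. Also
$\chi[\fb^\pm]=1$. The modules $J$ and $J'$ are generated by $[\fb^\pm]$
under the $T_\sigma$ alone, so on each of them $\chi$ is a nonzero constant
multiple of $\int_K$. We have $\chi\circ\Phi=\varepsilon\chi$, and the
Gindikin--Karpelevich formula gives, up to a constant,
$$u\,\Delta'_q=\varepsilon\,\Delta_q .$$
As $\Delta_q$ and $\Delta'_q$ are coprime, $\Delta'_q$ divides
$\varepsilon$. Both are products of binomials with the same exponents
$\pm\beta$, so their Newton polytopes differ by a translation. Their
quotient is therefore a monomial, and $u$ equals $\Delta_q$ up to a unit.
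\end{proof}

\subsection*{The roots.}

We now work over $\CC$. The Lie algebra $\fg$ acts on functions by left
translations, and $\fu$, $\fp^-$ are the Lie algebras of $U$, $P^-$. The
vector $f^\lambda$ is an eigenvector of $\fp^-$. Consider the $\fg$-modules
$$M(\lambda)={\mathcal U}(\fg)\otimes_{{\mathcal U}(\fp^-)}\CC f^\lambda,
\qquad N(\lambda)=\CC[\Omega/P]\,f^\lambda,$$
and the natural map $\iota_\lambda:M(\lambda)\to N(\lambda)$. We need the
following facts (see \cite[Ch. 9]{Hu}).
\begin{itemize}
\item $M(\lambda)$ is a generalized Verma module, free of rank one over
${\mathcal U}(\fu)$. The module $N(\lambda)$ is its contravariant dual. So
$N(\lambda)$ has finite length and is finitely generated over
${\mathcal U}(\fu)$.
\item Both modules are graded by the height above $f^\lambda$. Their parts of
degree $\le n$ have the same dimension $r_n$, which is asymptotic to a
positive multiple of $n^{\dim U}$.
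\item The map $\iota_\lambda$ is bijective unless
$\pr{\lambda}{\beta}\in\ZZ$ for some string. Call the hyperplanes
$\pr\lambda\beta=k$, $k\in\ZZ$, the {\em walls}. Then the determinant
$d_n(\lambda)$ of $\iota_\lambda$ in degree $\le n$ is a product of
equations of walls.
\end{itemize}

Let ${\mathcal O}$ be one of the following discrete valuation rings: the
local ring of a wall in $\fa^*$, with its tautological weight $\lambda$, or
the ring $\CC[s]_{(s-s_0)}$, with $\lambda=s\mu$. Let $t$ be a uniformizer.
We form all the modules over ${\mathcal O}$. Then
$M(\lambda)\subset N(\lambda)$, with equality after inverting $t$. By
Nakayama's lemma in each degree, $N(\lambda)$ is finitely generated over
${\mathcal U}={\mathcal U}(\fu)\otimes{\mathcal O}$. The same holds for
$\lambda+\mu$.

The set $\Sigma={\mathcal U}\setminus t\,{\mathcal U}$ is multiplicative,
because ${\mathcal U}/t\,{\mathcal U}$ is a domain. It is an Ore set.
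Indeed, given $x\in\Sigma$ and $y\in{\mathcal U}$, the noetherian domain
${\mathcal U}$ has a relation $x'y=y'x$ with $x',y'$ not both divisible by
$t$, and this forces $x'\in\Sigma$. We denote by $X\mapsto X_\loc$ the exact
functor of localization at $\Sigma$. Each nonzero element of
${\mathcal U}_\loc$ is a unit times a power of $t$. So there is a unique
integer $\nu(\lambda)\geq0$ such that
$$M(\lambda)_\loc=t^{\nu(\lambda)}N(\lambda)_\loc .$$
Equivalently, both quotients of $M(\lambda)$ and of
$t^{\nu(\lambda)}N(\lambda)$ by their intersection localize to zero. A finite
dimensional $G$-module $E$ is filtered by trivial $\fu$-modules. Hence
\begin{equation}\label{tensor}
(E\otimes M(\lambda))_\loc=t^{\nu(\lambda)}(E\otimes N(\lambda))_\loc .
\end{equation}
We also need Weyl's dimension polynomial on $\fa^*$,
$$H(\lambda)=\prod_{\alpha\ {\rm root\ of}\ U}
\frac{\pr{\lambda+\rho}{\alpha^\vee}}{\pr\rho{\alpha^\vee}} .$$

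\begin{proposition}\label{depth}
Put $\nu=\nu(\lambda)$ and $\nu'=\nu(\lambda+\mu)$.
\begin{enumerate}
\item If $0\neq b\in{\mathcal O}$ and
$bf^\lambda\in(\DD\otimes{\mathcal O})f^{\lambda+\mu}$, then
$\ord\,b\geq\nu'-\nu$.
\item $\nu'-\nu\geq0$ and
$\nu'-\nu\geq\ord\,H(\lambda)-\ord\,H(\lambda+\mu)$.
\item $\nu=\lim_{n\to\infty}\ord\,d_n(\lambda)/r_n$, and likewise for
$\nu'$.
\end{enumerate}
\end{proposition}

\begin{proof}
1. We have $\DD=\CC[G]\cdot{\mathcal U}(\fg)$. So there is a finite
dimensional $G$-submodule $E\subset\CC[G]$ such that $bf^\lambda$ lies in
the image of $E\otimes M(\lambda+\mu)$ under the multiplication map
$$E\otimes N(\lambda+\mu)\longrightarrow
{\mathcal N}=(\CC[\Omega]\otimes{\mathcal O})f^\lambda .$$
This map is $\fg$-linear, so that image contains $bM(\lambda)$. By
(\ref{tensor}),
$$b\,t^\nu N(\lambda)_\loc\subset t^{\nu'}{\mathcal N}_\loc .$$
The quotient ${\mathcal N}/N(\lambda)$ is free over ${\mathcal O}$, so its
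localization has no $t$-torsion. Therefore
$b\,t^\nu N(\lambda)_\loc\subset t^{\nu'}N(\lambda)_\loc$.

2. Let $V$ be the span of the left translates of $f^\mu$. Multiplication
maps $V\otimes N(\lambda)$ to $N(\lambda+\mu)$, and the image of
$V\otimes M(\lambda)$ contains $M(\lambda+\mu)$. By (\ref{tensor}) this
gives $\nu'\geq\nu$.

Next consider the $\fg$-linear map $M(\lambda+\mu)\to V\otimes M(\lambda)$
which sends $f^{\lambda+\mu}$ to $f^\mu\otimes f^\lambda$. We take its
adjoint, and the adjoint of the multiplication:
$$Q:V^*\otimes M(\lambda+\mu)\to M(\lambda),\qquad
j:N(\lambda)\to V^*\otimes N(\lambda+\mu).$$
After inverting $t$ the composite $Qj$ is defined. It is an endomorphism of
$M(\lambda)[1/t]$, hence a scalar $\kappa(\lambda)$. By (\ref{tensor}) it
maps $N(\lambda)_\loc$ into
$t^{-\nu'}M(\lambda)_\loc=t^{\nu-\nu'}N(\lambda)_\loc$. Thus
$\ord\,\kappa\geq\nu-\nu'$.

It remains to see that $\kappa(\lambda)=H(\lambda+\mu)/H(\lambda)$. To
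compute $Qj(f^\lambda)$ one only has to invert $\iota_{\lambda+\mu}$ up to a
fixed degree $n$. So $\kappa$ is a rational function on $\fa^*$, regular
where $d_n(\lambda+\mu)\neq0$. It suffices to evaluate it at the dominant
$\lambda\in\Lambda$ with this property. There our two maps descend to the
finite dimensional modules $V_\lambda$ and $V_{\lambda+\mu}$ generated by
$f^\lambda$ and $f^{\lambda+\mu}$. They become the inclusion of
$V_{\lambda+\mu}$ in $V\otimes V_\lambda$ and the projection onto it. Hence
$Qj$ is the partial trace over $V$ of the projector onto $V_{\lambda+\mu}$.
Taking the full trace we get
$\kappa(\lambda)\dim V_\lambda=\dim V_{\lambda+\mu}$.

3. Let $X$ be the quotient of $M(\lambda)$, or of $t^\nu N(\lambda)$, by
their intersection. It is graded, finitely generated and killed by a power
of $t$, and $X_\loc=0$. So it has a finite filtration whose factors are
quotients of modules ${\mathcal U}/(t\,{\mathcal U}+{\mathcal U}x)$, with
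$x\in\Sigma$ homogeneous. In degree $\le n$ such a module has length
$r_n-r_{n-\deg x}=o(r_n)$. Now $\ord\,d_n(\lambda)$ is the length of
$N(\lambda)/M(\lambda)$ in degree $\le n$. It is therefore
$\nu r_n+o(r_n)$.
\end{proof}

\begin{proposition}\label{roots}
The polynomial $\Delta(s\mu)$ divides $b_\mu(s)$. Moreover, $\Delta(\lambda)$
divides every $b\in\CC[\fa^*]$ such that
$b(\lambda)f^\lambda\in\DD[\lambda]f^{\lambda+\mu}$.
\end{proposition}

\begin{proof}
For a wall $\Pi$, let $\nu(\Pi)$ be the integer $\nu$ for its local ring. Let
$h(\Pi)$ and $\delta(\Pi)$ be the orders of $H$ and $\Delta$ along $\Pi$.
Note that $\Pi+\mu$ is again a wall. We claim that
\begin{equation}\label{wall}
\nu(\Pi+\mu)-\nu(\Pi)\geq\delta(\Pi).
\end{equation}
By part 2 of proposition \ref{depth} we can suppose that $\delta(\Pi)>0$,
and it is enough to prove that $h(\Pi)-h(\Pi+\mu)\geq\delta(\Pi)$.

Only the strings with $\beta$ constant on $\Pi$ matter. For such a string let
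$x$ be the value of $\pr{\lambda+\rho_P}\beta$ on $\Pi$, and put
$m=(a'-a)/2$. By (\ref{centre}), the string contributes $1$
\begin{itemize}
\item to $h(\Pi)$, if $x\in\{-m,-m+1,\dots,m\}$;
\item to $h(\Pi+\mu)$, if $x+\pr\mu\beta\in\{-m,-m+1,\dots,m\}$;
\item to $\delta(\Pi)$, if $x=m$;
\end{itemize}
and it contributes $0$ otherwise. Since $\delta(\Pi)>0$, one of these strings
has $x\geq0$. Then all of them do, because their forms $\beta$ are positively
proportional. As $\pr\mu\beta$ is a positive integer, the second and third
conditions exclude each other, and each of them implies the first. This
proves (\ref{wall}). Part 1 of proposition \ref{depth} now gives the
assertion in several variables.

For one variable take ${\mathcal O}=\CC[s]_{(s-s_0)}$. The line $\CC\mu$ is
transverse to all the walls, and only finitely many walls pass through
$s_0\mu$. Since $d_n$ is a product of equations of walls, part 3 gives
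$$\nu=\sum_{\Pi\ni s_0\mu}\nu(\Pi),\qquad
\nu'=\sum_{\Pi\ni s_0\mu}\nu(\Pi+\mu).$$
By part 1 and (\ref{wall}),
$$\ord_{s_0}b_\mu\ \geq\ \nu'-\nu\ \geq\ \sum_{\Pi\ni s_0\mu}\delta(\Pi)
\ =\ \ord_{s_0}\Delta(s\mu).$$
\end{proof}

\subsection*{The conjecture.}

\begin{thm}\label{main}
Let $\mu\neq0$ be a dominant weight, $F$ a $p$-adic field and $\varphi$ a
locally constant, compactly supported function on $G(F)$.
\begin{enumerate}
\item If $s_0$ is a pole of order $k$ of $Z_\mu(s,\varphi)$, then
${\rm Re}(s_0)$ is a root of $b_\mu(s)$ of multiplicity at least $k$.
\item If $Z(\lambda,\varphi)$ has a pole of order $k$ along a hyperplane
$\pr\lambda\beta=\tau$, then every element of the Bernstein--Sato ideal of
$(f_i)_{\mu_i>0}$ vanishes to order at least $k$ along
$\pr\lambda\beta={\rm Re}(\tau)$. All the poles of $Z(\lambda,\varphi)$ lie
on such hyperplanes.
\end{enumerate}
\end{thm}

\begin{proof}
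By proposition \ref{poles}, $\Delta_q(s\mu)Z_\mu(s,\varphi)$ is entire. The
factor of $\Delta_q(s\mu)$ attached to a string has simple zeros, all with
real part $-a/\pr\mu\beta$. So a pole of order $k$ requires at least $k$
strings with $\pr\mu\beta\,{\rm Re}(s_0)+a=0$. Proposition \ref{roots} gives
the first assertion. The second follows in the same way, applying
proposition \ref{roots} to the weight $\sum_{\mu_i>0}\varpi_i$.
\end{proof}

\noindent{\it Remark.-} The theorem contains the conjecture in its usual
form, for polynomials on an affine space. Let $\dot w_0$ represent $w_0$, and
consider the polynomial $g_\mu(u)=f^\mu(\dot w_0u)$ on the affine space
$U^-$. On $\dot w_0\Omega\simeq U^-\times P$ the function $f^\mu$ is $g_\mu$
times a unit. So each zeta function of $g_\mu$ is some $Z_\mu(s,\varphi)$.
This open set meets the closed orbit of $P^-\times P$, hence it meets every
orbit. The local Bernstein--Sato polynomial is constant on the orbits.
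Therefore the Bernstein--Sato polynomial of $g_\mu$ is $b_\mu$.

\medskip

\noindent{\it Remark.-} If $\varphi$ is the characteristic function of $K$,
then $Z(\lambda,\varphi)$ is a constant multiple of $\Delta'_q/\Delta_q$. So
proposition \ref{poles} is sharp. In particular, if $\mu$ is fundamental,
each root of $\Delta(s\mu)$ is a pole, and its order is its multiplicity in
$\Delta(s\mu)$.

\section{Examples in types $C_n$ and $E_8$.}

Take $G=Sp_{2n}$ and $\mu=\varpi_k$, and put $m=n-k$. In suitable coordinates
$$g_\mu=\det(Y+X^tJ_mX),$$
where $Y$ is a generic symmetric $k\times k$ matrix, $X$ is a generic
$2m\times k$ matrix and $J_m$ is the standard symplectic matrix of size
$2m$. The dual nilradical has two graded pieces.
\begin{itemize}
\item The piece with $\pr\mu\beta=1$ is $\CC^k\otimes\CC^{2m+1}$. Its strings
begin at the heights $1,2,\dots,\min(k,2m+1)$.
\item The piece with $\pr\mu\beta=2$ is $\bigwedge^2\CC^k$. It has
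$\lfloor k/2\rfloor$ strings, which begin at the heights $2m+3,2m+5,\dots$
\end{itemize}
Therefore
$$\Delta(s\mu)=\prod_{i=1}^{\min(k,2m+1)}(s+i)
\prod_{j=1}^{\lfloor k/2\rfloor}(2s+2m+2j+1).$$
This polynomial gives the real parts and the maximal orders of the poles, and
it divides the Bernstein--Sato polynomial. For $m=0$ we recover the known
case of the symmetric determinant.

\medskip

Now take $G$ of type $E_8$ and let $\mu$ be the fundamental weight of the
trivalent node. Then $g_\mu$ is a polynomial in $106$ variables and $L$ has
type $A_1\times A_2\times A_4$. The Clebsch--Gordan rule gives $22$ strings:
$$\begin{array}{c|c|l|l}
\pr\mu\beta & \mbox{module} & \mbox{lengths} & \mbox{heights } a\\ \hline
1 & 2\otimes3\otimes5 & 8,6,6,4,4,2 & 1,2,2,3,3,4\\
2 & 3\otimes10 & 9,7,5,5,3,1 & 5,6,7,7,8,9\\
3 & 2\otimes10 & 8,6,4,2 & 10,11,12,13\\
4 & 3\otimes5 & 7,5,3 & 15,16,17\\
5 & 2\otimes3 & 4,2 & 21,22\\
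6 & 5 & 5 & 25
\end{array}$$
For the characteristic function of $K$, the zeta function has a pole of order
$4$ at $-4$, a pole of order $3$ at $-3$, poles of order $2$ at $-2$ and
$-7/2$, and eleven simple real poles. No other test function gives a new real
part or a higher order. By theorem \ref{main}, these fifteen numbers are
roots of $b_\mu$, with at least those multiplicities.

\end{document}
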